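\documentclass[12pt,a4paper,reqno]{amsart}

\usepackage{amsmath, amssymb, amsthm, enumerate}

\newcommand{\IR}{\mathbb{R}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\dd}{\textup{d}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\numberwithin{equation}{section}

\title[Infinitely many stable Einstein metrics]{Closed manifolds with infinitely many \\ strictly stable Einstein metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that in every dimension $n \geq 6$ there is a closed manifold which carries infinitely many strictly stable Einstein metrics.
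These metrics have negative scalar curvature, although the manifold admits a metric of positive scalar curvature.
If $n = 15$ or $n \geq 36$, the manifold can be chosen to be $3$-connected.
\end{abstract}
\maketitle

\section{Introduction}
The aim of this paper is to show that the normalized Ricci flow on a closed manifold can have infinitely many attracting fixed points.
Recall that an Einstein metric is \emph{strictly stable} if the operator $L = \nabla^*\nabla - 2 \mathring{R}$ is positive on tracefree and divergence free symmetric $2$-tensors.
Up to scaling and diffeomorphisms, such a metric is isolated among Einstein metrics.
If its scalar curvature is negative, then it attracts all nearby solutions of the normalized Ricci flow and it is a local maximum of the Yamabe functional (see \cite{Ye}, \cite{Kro}).
So it is natural to ask whether a closed manifold can carry only finitely many of these metrics, and whether they have to realize its Yamabe invariant.
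We answer both questions in the negative.

Our manifolds are obtained as follows.
Let $(X^m, g_X)$, $m \geq 3$, be a closed Einstein manifold with $\Ric = -2 g_X$.
We call an isometry $\sigma$ of $X$ a \emph{reflection} if $X$ is the double of a compact connected manifold $Y$ with nonempty boundary and $\sigma$ is the involution which exchanges the two halves.
From $Y$ we form the closed $(m+3)$-manifold
\[ \partial (D^4 \times Y) = (S^3 \times Y) \cup (D^4 \times \partial Y). \]
It has an effective $SO(4)$-action and hence a metric of positive scalar curvature (\cite{LY}).

Our main result is:
\begin{Theorem} \label{Thm:main}
Assume that $g_X$ is strictly stable and that $\partial Y$ is disconnected.
Then $\partial (D^4 \times Y)$ carries a sequence of strictly stable Einstein metrics $g_i$ with $\Ric_{g_i} = -2 g_i$ and $\vol g_i \to \infty$.
\end{Theorem}

The theorem applies to hyperbolic manifolds.
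Since its output is again strictly stable, it can also be applied several times in a row.
This gives:
\begin{Corollary} \label{Cor:main}
For every $n \geq 6$ there is a closed $n$-manifold which admits a metric of positive scalar curvature and carries infinitely many pairwise non-homothetic strictly stable Einstein metrics of negative scalar curvature.
If $n = 15$ or $n \geq 36$, then there is a $3$-connected manifold with these properties.
\end{Corollary}

On these manifolds the Yamabe invariant is positive, while the Yamabe functional has local maxima whose values tend to $-\infty$.

Here is an outline of the proof.
By Dehn filling a Klein bottle cusp, we find a closed hyperbolic $3$-manifold $B$ with an involution $\tau$ whose only two fixed points lie on a very short geodesic $\gamma$.
The orbifold $(B \times X)/(\tau \times \sigma)$ is Einstein.
Transversally to $\partial Y$, it looks like $(S^1 \times \IR^3)/\pm 1$ near its singular set.
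We now alter the slope of the Dehn filling, in opposite directions over the two halves of $X$.
This has almost no effect on the curvature, but it replaces $S^1 \times \IR^3$ by a circle bundle of degree $4$ over $\IR^3 \setminus \{0\}$.
The quotient of this bundle is the end of the Atiyah--Hitchin manifold, which we glue in.
All the pieces are stable, and we prove a lower bound for $L$ which does not depend on $B$.
This bound yields the Einstein metric as well as its stability.
Finally, the Atiyah--Hitchin manifold can be glued in in two ways.
If both ways are used, then the fundamental group of $B$ is killed and the diffeomorphism type of the result does not depend on $B$.
It is only here that we need $\partial Y$ to be disconnected.

Let us compare this with earlier work.
Wang and Ziller (\cite{WZ}) and B\"ohm (\cite{Boh}) found infinite sequences of Einstein metrics of positive scalar curvature on a fixed manifold; see \cite{WW} and \cite{Ver} for instability results on these.
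Strictly stable negative Einstein metrics are provided by hyperbolic manifolds (\cite{Koi}) and by the negatively curved examples of Fine--Premoselli (\cite{FP}) and Hamenst\"adt--J\"ackel (\cite{HJ}).
These manifolds are aspherical, as are the Dehn fillings of Anderson (\cite{And}) and Bamler (\cite{Bam}).
Closest to Corollary \ref{Cor:main} is the work of Catanese and LeBrun (\cite{CL}, see also \cite{LL}), who found negative K\"ahler--Einstein metrics on simply connected manifolds that admit positive scalar curvature.
For K\"ahler--Einstein metrics of this sign one has $L \geq 0$ (\cite{DWW}), but the metrics of \cite{CL} have moduli and so they are not strictly stable.
We know of no example in the literature of a closed manifold with infinitely many strictly stable Einstein metrics.

We use several ideas of other authors.
The Atiyah--Hitchin manifold was proposed as a model for the fixed points of an involution in a collapsed circle bundle by Sen (\cite{Sen}).
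Foscolo (\cite{Fos}) carried out such a gluing for hyperk\"ahler metrics on the K3 surface.
As in \cite{And} and \cite{Bam}, we work in the Bianchi gauge of \cite{Biq}, measure H\"older norms on local covers and prove the linear estimate by a blow-up argument.

Volumes cannot tend to infinity on a fixed manifold of dimension at most $4$, by Mostow rigidity and the Gauss--Bonnet formula.
Our method says nothing about dimension $5$, because hyperbolic surfaces are not strictly stable.

Section \ref{sec:Prel} introduces the building blocks.
We assemble them in section \ref{sec:constr} and identify the resulting manifold in section \ref{sec:top}.
Section \ref{sec:norms} sets up the norms.
In section \ref{sec:perturb} we deduce the results from two linear estimates, which are proved in section \ref{sec:est}.
The analysis on the Atiyah--Hitchin manifold is postponed to section \ref{sec:AH}.

\section{Preliminaries} \label{sec:Prel}
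\subsection{Stability}
For a metric $g$ and a compactly supported symmetric $2$-tensor $h$ we put
\[ L h = \nabla^*\nabla h - 2 \mathring{R} h, \qquad Q(h) = \int |\nabla h|^2 - 2 \langle \mathring{R} h, h \rangle. \]
Suppose that the manifold is closed and $\Ric = -2g$.
Then $L = \triangle_L + 4$, where $\triangle_L$ is the Lichnerowicz Laplacian.
The maps $u \mapsto u g$ and $\omega \mapsto \delta^* \omega$ intertwine the Hodge Laplacian with $\triangle_L$ (see \cite{Bes}).
So $L \geq 4$ on the orthogonal complement of the tracefree and divergence free tensors.
Hence $g$ is strictly stable if and only if the first eigenvalue $\lambda(g)$ of $L$ on \emph{all} symmetric $2$-tensors is positive.

\begin{Lemma} \label{Lem:stable}
\begin{enumerate}[(a)]
\item A closed $m$-manifold of constant curvature $-1$ has $\lambda \geq m-2$.
\item If $g_1$ and $g_2$ are metrics on closed manifolds with $\Ric_{g_i} = -2 g_i$, then $\lambda(g_1 + g_2) \geq \min \{ \lambda(g_1), \lambda(g_2), 2 \}$.
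\end{enumerate}
\end{Lemma}
\begin{proof}
Part (a) is Koiso's Weitzenb\"ock formula (\cite{Koi}, see also \cite[Section 2.2]{Bam}).
For (b), split $h$ into its two diagonal blocks and its mixed block.
The operator $L$ respects this splitting.
On the $i$-th diagonal block we have $L \geq \lambda(g_i)$.
On the mixed block $\mathring{R}$ vanishes, and Bochner's formula gives $\nabla^*\nabla \geq 2$ on $1$-forms of the first factor.
\end{proof}

\subsection{Hyperbolic $3$-manifolds with a short symmetric geodesic}
\begin{Lemma} \label{Lem:B}
There is a sequence of closed orientable hyperbolic $3$-manifolds $B$ with $\vol B \to \infty$, each with an isometric involution $\tau$ and a closed geodesic $\gamma$, such that the following holds.
\begin{enumerate}[(i)]
\item $\gamma$ is a shortest closed geodesic of $B$ and its length $\ell$ tends to $0$.
\item The tube of radius $3$ around $\gamma$ is embedded and has the metric
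\[ \dd\rho^2 + \sinh^2 \rho \, \dd\varphi^2 + \ell^2 \cosh^2 \rho \, \dd\psi^2, \qquad \varphi \in \IR/2\pi\IZ, \quad \psi \in \IR/\IZ. \]
On this tube $\tau(\rho, \varphi, \psi) = (\rho, \varphi + \pi, -\psi)$, and $\tau$ has no fixed points outside $\gamma$.
\item Let $N = B \setminus \{ \rho < 1 \}$ and $\overline{N} = N/\tau$.
The group of the Klein bottle $\partial \overline{N}$ is generated by the $\psi$-circle $c$ and an orientation reversing loop $a$.
These two elements normally generate $\pi_1(\overline{N})$.
Moreover, $H_1(\overline{N}) \cong \IZ$ is generated by $a$, the loop $c$ is null-homologous and $H_j(\overline{N}) = 0$ for $j \geq 2$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Let $E$ be the non-orientable $S^2$-bundle over $S^1$.
By a theorem of Myers (\cite{Mye}), every loop in a closed $3$-manifold, orientable or not, is homotopic to a knot whose complement is hyperbolic of finite volume.
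We apply this to a generator of $\pi_1(E) \cong \IZ$ and call the complement $\overline{N}_1$.
It has a single cusp, whose cross-section is a Klein bottle.
The cusp group is generated by the meridian $c$ and by an orientation reversing loop $a_1$ which generates $\pi_1(E)$, and we have $a_1 c a_1^{-1} = c^{-1}$.
The orientation cover $N_1$ has one cusp, with group $\langle a_1^2, c \rangle$.

We apply Thurston's Dehn filling theorem (\cite{Thu}) to $N_1$.
For large $p$ there is a unique small deformation of the hyperbolic structure whose completion is an orbifold with meridian $a_1^2$ and cone angle $2\pi/p$ along the added core geodesic.
As $p \to \infty$, the volume tends to $\vol N_1$, the length of the core tends to $0$ and the lengths of all other closed geodesics stay bounded from below.
The deck transformation of $N_1$ preserves the slope $a_1^2$.
So by uniqueness the deformation descends to $\overline{N}_1$ (see \cite{DP} for a discussion of such deformations).

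Now let $p$ be odd.
The $p$-fold cyclic cover of $E$ is again $E$.
It restricts to a cover $\overline{N}_p$ of $\overline{N}_1$, which is again the complement of a knot that generates $\pi_1(E)$.
Its cusp group is generated by $a = a_1^p$ and $c$.
Lift the deformed structure to the orientation cover of $\overline{N}_p$ and let $B$ be the completion.
The cone angle along the core $\gamma$ is now $2\pi$.
So $B$ is a hyperbolic manifold, its volume grows linearly in $p$ and (i) holds.

The deck transformation extends to an isometry $\tau$ of $B$.
It acts freely on $B \setminus \gamma$ and it reverses $\gamma$, because it sends $c$ to $c^{-1}$.
So $\tau$ has exactly two fixed points, and its differential at both of them is $-1$.
The translation along $\gamma$ is therefore a product of two point reflections of hyperbolic space and has no rotational part.
Since the radius of the Margulis tube tends to infinity, we get (ii).
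The loop $c$ and the $\psi$-circle agree up to sign, as both generate the $(-1)$-eigenspace of $\tau$ on $H_1(\partial N)$.

Finally, $\overline{N}$ is the exterior of a knot in $E$ with meridian $c$, and $a$ generates $\pi_1(E)$.
So $a$ and $c$ normally generate $\pi_1(\overline{N})$.
In the exact sequence
\[ H_2(E) \to H_2(E, \overline{N}) \cong \IZ_2 \to H_1(\overline{N}) \to H_1(E) \to 0 \]
the first map is onto, since a fibre of $E$ meets the knot an odd number of times.
Hence $H_1(\overline{N}) \cong H_1(E)$.
As $\overline{N}$ is homotopy equivalent to a $2$-complex of Euler characteristic $0$, its higher homology vanishes.
\end{proof}

\subsection{The Atiyah--Hitchin metric} \label{subsec:AH}
On $\IR^3$ we use cylindrical coordinates $(\rho, \varphi, t)$ and put $r = \sqrt{\rho^2 + t^2}$.
Consider the trivial circle bundle over $\{ \rho > 0 \}$ with fibre coordinate $\psi \in \IR/\IZ$.
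We extend it to a circle bundle $\cP$ over $\IR^3 \setminus \{0\}$ by declaring $\psi \pm \varphi/\pi$ to be a smooth fibre coordinate near the half-axis $\{ \rho = 0, \pm t > 0 \}$.
Then
\[ \eta = \dd\psi + \frac{t}{\pi r} \dd\varphi \]
is a smooth connection on $\cP$, and $\iota(\rho, \varphi, t, \psi) = (\rho, \varphi + \pi, -t, -\psi)$ is a free involution with $\iota^* \eta = -\eta$.

Let $(\cA, g_{AH})$ be the moduli space of centered $SU(2)$-monopoles of charge $2$, with a suitable scaling of its metric.
We need the following facts.
The first three can be found in \cite{AH} and \cite{GM}.
\begin{enumerate}[({A}1)]
\item $\cA$ is a complete hyperk\"ahler $4$-manifold.
It is diffeomorphic to a plane bundle over $\IR P^2$.
\item For some large $R_0$, the complement of a disc subbundle is identified with $\{ r > R_0 \} \subset \cP/\iota$, and there
\[ g_{AH} = V g_{\IR^3} + V^{-1} \eta^2, \qquad V = 1 - \frac{1}{\pi r}, \]
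up to an error which decays exponentially with all derivatives.
\item A fibre of $\cP$ represents the generator of $\pi_1(\cA) \cong \IZ_2$.
\item $\cA$ has no nonzero harmonic $2$-forms in $L^2$.
\end{enumerate}
The last fact is due to Hitchin (\cite{Hit}): the $L^2$ harmonic forms on the double cover of $\cA$ form a line, on which the deck transformation acts by $-1$.

We fix a smooth function $\hat r \geq 1$ on $\cA$ which equals $r$ on $\{ r \geq 2 R_0 \}$ and is smaller than $2R_0$ elsewhere.
By (A2) we have $|\nabla^j \Rm| \leq C_j \hat r^{-3-j}$.
Every compactly supported function $u$ on $\cA$ satisfies
\begin{equation} \label{eq:HardyAH}
\int \hat r^{-2} u^2 \leq C \int |\nabla u|^2.
\end{equation}
On the end this is the inequality $\int_R^\infty u^2 \dd r \leq 4 \int_R^\infty r^2 (u')^2 \dd r$, and on the remaining compact set it then follows from the Poincar\'e inequality.

\section{The approximate metric} \label{sec:constr}
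Fix $X$, $\sigma$ and $Y$ as in Theorem \ref{Thm:main}.
Write the totally geodesic hypersurface $S = \partial Y$ as a disjoint union of two nonempty closed hypersurfaces $S_0$ and $S_1$.
Let $B$ be one of the manifolds from Lemma \ref{Lem:B}.
From now on $\ell$ is assumed to be small.
All constants may depend on $X$, but not on $B$.

Choose $r_0 \in (0, \frac14)$ small and a smooth function $t : X \to \IR$ with $t \circ \sigma = -t$, such that $t$ is the signed distance to $S$ on the $2r_0$-neighborhood of $S$ and $t \geq 2r_0$ on the rest of $Y$.
We take $t$ to be a function of the signed distance.
On $\{ \rho < 3 \} \subset B \times X$ put $r = \sqrt{\rho^2 + t^2}$.

Remove $\gamma \times X$ from $B \times X$.
Then glue $\gamma \times (X \setminus S)$ back in by declaring $\psi \pm \varphi/\pi$ to be a smooth coordinate near $\rho = 0$ wherever $\pm t > 0$.
Call the resulting open manifold $\widehat{M}$.
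Its part $\{ \rho < 3 \}$ is a circle bundle over $(D \times X) \setminus (\{0\} \times S)$, where $D$ is a hyperbolic disc of radius $3$.
Let $\zeta(\rho)$ be a cutoff function which is $1$ for $\rho \leq \frac12$ and $0$ for $\rho \geq \frac34$.
On this circle bundle we set
\[ \eta = \dd\psi + \zeta(\rho) \frac{t}{\pi r} \dd\varphi, \qquad g_\infty = \dd\rho^2 + \sinh^2 \rho \, \dd\varphi^2 + \ell^2 \cosh^2 \rho \; \eta^2 + g_X. \]
For $\rho \geq \frac34$ this is the product metric of $B \times X$, and so $g_\infty$ extends to all of $\widehat{M}$.
The map $\tau \times \sigma$ induces a free isometric involution $\iota$ of $(\widehat{M}, g_\infty)$.

In Fermi coordinates around $S$, the part $\{ r \leq r_0 \}$ of $\widehat{M}/\iota$ is the product of $\{ r \leq r_0 \} \subset \cP/\iota$ with $S$.
We identify its subset $\{ r > R_0 \ell \}$ with a subset of $\cA \times S$.
Over $S_0$ we do this by the dilation of $\IR^3$ with factor $\ell^{-1}$.
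Over $S_1$ we compose this dilation with the map $\psi \mapsto \psi + \frac12$, which commutes with $\iota$ and preserves $\eta$.
Now we replace $\{ r \leq 2 R_0 \ell \}$ by $\{ \hat r \leq 2R_0 \} \times S$.
The result is a closed manifold $M$.
It contains the subset $U = \{ \hat r \leq r_0/\ell \} \times S$, on which we have the second metric
\[ g_0 = \ell^2 g_{AH} + g_S. \]

We define a scale function $s \geq \ell$ on $M$.
On $U$ we put $s = \ell \hat r$.
Outside $U$ we continue $s$ as a fixed smooth nondecreasing function of $r$, which is equal to the constant $2r_0$ for $r \geq 3 r_0$ and outside the tube.
Let $\chi$ be a fixed cutoff function which is $1$ on $[0,1]$ and $0$ on $[2, \infty)$.
Our approximate Einstein metric is
\[ g = \chi(\ell^{-1/3} s) \, g_0 + \big( 1 - \chi(\ell^{-1/3} s) \big) \, g_\infty. \]

For a tensor $T$ we write $T = O(u)$ if $s^j |\nabla^j T| \leq C_j u$ for all $j \geq 0$.
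\begin{Lemma} \label{Lem:approx}
\begin{enumerate}[(a)]
\item On $\{ 2R_0 \ell \leq s \leq r_0 \}$ we have $g_0 - g_\infty = O(\ell s^{-1} + s^2)$.
\item $\Rm_g = O(1 + \ell s^{-3})$.
\item The tensor $\cE = \Ric_g + 2g$ vanishes outside the tube $\{ \rho \leq 1 \}$ (which is understood to contain $U$) and satisfies $\cE = O(\min \{ 1, \ell s^{-3} \})$.
\end{enumerate}
\end{Lemma}
\begin{proof}
We compare both metrics in (a) with $g_{\IR^3} + \ell^2 \eta^2 + g_S$.
By (A2), the metric $g_0$ differs from it by $O(\ell s^{-1})$.
Since $S$ is totally geodesic, $g_\infty$ differs from it by $O(s^2)$.

Next, we have $\dd\eta = O(s^{-2})$.
So over a ball of radius $\varepsilon s$ in $D \times X$, where $\varepsilon > 0$ is small and fixed, there is a fibre coordinate $\psi'$ with $\eta = \dd\psi' + O(s^{-1})$.
In this coordinate, $g_\infty$ differs from the Einstein metric of $B \times X$ by $O(\ell s^{-1})$.
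This proves (b) and (c) for $s \geq 2\ell^{1/3}$.
For $s \leq \ell^{1/3}$ they hold since $g_{AH}$ is Ricci flat and has cubic curvature decay.
In between, (a) gives $g - g_0 = O(s^2)$, which changes the curvature by $O(1)$.
\end{proof}

We also note that $\vol(M,g) = (1 + o(1)) \vol B \cdot \vol Y$ as $\ell \to 0$.
Furthermore, let $K$ be a finite group of isometries of $X$ which commutes with $\sigma$ and preserves $Y$, $S_0$ and $S_1$.
Then $K$ acts on $M$ through the factors $X$ and $S$, and it preserves $g$ and $s$.

\section{The topology of $M$} \label{sec:top}
Over $\{ t \geq r_0 \} \cong Y$ the manifold $M$ is a product $B' \times Y$, where $B'$ is a Dehn filling of $N$.
Over the neighborhood $\{ |t| \leq r_0 \}$ of $S_i$ it is a product $Z_i \times S_i$, where $Z_i$ is a compact $4$-manifold with boundary $B'$.
Thus
\begin{equation} \label{eq:decomp}
M = (B' \times Y) \cup (Z_0 \times S_0) \cup (Z_1 \times S_1).
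\end{equation}

\begin{Lemma} \label{Lem:Z}
The manifolds $Z_0$ and $Z_1$ are acyclic, the maps $\pi_1(B') \to \pi_1(Z_i)$ are onto and $Z_0 \cup_{B'} Z_1$ is a homotopy $4$-sphere.
\end{Lemma}
\begin{proof}
The part of $Z_i$ outside the tube $\{ \rho < 1 \}$ is $(N \times [-r_0, r_0])/\iota$, an interval bundle over $\overline{N}$.
The remaining part is a deformation retract of $\cA$.
So up to homotopy $Z_i = \overline{N} \cup_{\partial \overline{N}} \cA$.

By (A3), the homomorphism $\pi_1(\partial \overline{N}) \to \pi_1(\cA) \cong \IZ_2$ is nonzero on $c$.
The map $\psi \mapsto \psi + \frac12$ of the Klein bottle sends $a$ to $a c^{\pm 1}$.
Hence this homomorphism kills $a$ for one value of $i$ and $ac$ for the other.
For the rest of this proof we number the $Z_i$ so that $a$ is killed in $Z_0$.

By Lemma \ref{Lem:B}(iii), the map from $H_1(\partial \overline{N}) \cong \IZ \oplus \IZ_2$ to $H_1(\overline{N}) \oplus H_1(\cA)$ is an isomorphism.
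None of the three spaces has homology in higher degrees.
So $Z_i$ is acyclic by the Mayer--Vietoris sequence.
It follows that $B'$ and $Z_0 \cup Z_1$ are homology spheres.

The group $\pi_1(Z_i)$ is a quotient of $\pi_1(\overline{N})$ in which an orientation reversing element is killed.
Therefore the index $2$ subgroup $\pi_1(N)$ maps onto it, and so does $\pi_1(B')$.
In particular, $\Gamma = \pi_1(Z_0 \cup Z_1)$ is a quotient of $\pi_1(N)$ and of $\pi_1(Z_0)$.
For $x \in \pi_1(N)$, the elements $x$, $a x a^{-1}$ and $a (c x c^{-1}) a^{-1}$ of $\pi_1(N)$ have the same image in $\Gamma$.
Applying the first of these relations to $c x c^{-1}$, we see that $c$ is central in $\Gamma$.
The group $\Gamma / \langle c \rangle$ is a quotient of $\pi_1(\overline{N}) / \langle\langle a, c \rangle\rangle$, which is trivial.
So $\Gamma$ is cyclic, and it vanishes since $H_1(Z_0 \cup Z_1) = 0$.
\end{proof}

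\begin{Lemma} \label{Lem:pi1}
Let $T$ be a connected finite complex with disjoint nonempty subcomplexes $F_0$ and $F_1$, and let
\[ T' = (B' \times T) \cup (Z_0 \times F_0) \cup (Z_1 \times F_1). \]
Then the projection $T' \to T$ induces isomorphisms on $\pi_1$ and on $H_j$ for $j \leq 3$.
\end{Lemma}
\begin{proof}
Since $\pi_1(B') \to \pi_1(Z_i)$ is onto, van Kampen's theorem shows that $\pi_1(T')$ is the quotient of $\pi_1(B') \times \pi_1(T)$ by the two kernels.
This quotient is $\pi_1(Z_0 \cup Z_1) \times \pi_1(T) = \pi_1(T)$.

A degree one map $B' \to S^3$ extends to maps $Z_i \to D^4$.
These induce a homology equivalence from $T'$ to $T'' = (S^3 \times T) \cup (D^4 \times F)$, where $F = F_0 \cup F_1$.
Finally, $H_j(D^4 \times T, T'') \cong H_{j-4}(T, F)$ vanishes for $j \leq 4$.
\end{proof}

\begin{Proposition} \label{Prop:top}
$M$ is diffeomorphic to $M' = \partial (D^4 \times Y)$.
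\end{Proposition}
\begin{proof}
Let $H$ be the complement of an open ball in $Z_0$.
It is a homology cobordism from $B'$ to $S^3$.
The manifold $Z_0 \cup H \cup D^4$ is the double of $Z_0$ and bounds the acyclic manifold $V_0 = Z_0 \times [0,1]$.
The homotopy $4$-sphere $Z_1 \cup H \cup D^4$ bounds a smooth contractible manifold $V_1$ (\cite{KM}).
So
\[ W = (H \times Y) \cup (V_0 \times S_0) \cup (V_1 \times S_1) \]
is a cobordism from $M$ to $M'$.
The projections of $M$, $M'$ and $W$ to $Y$ induce isomorphisms on fundamental groups.
For $M$ this is Lemma \ref{Lem:pi1}.
The same argument applies to $M'$, and also to $W$, since $\pi_1(H) \to \pi_1(V_0)$ is onto and $\pi_1(V_1) = 1$.

Triangulate $(Y,S)$ and filter the cellular chain complex of $(W, M)$ over $\IZ[\pi_1 Y]$ by the simplices of $Y$.
Up to a shift, each subquotient is the tensor product of $\IZ[\pi_1 Y]$ with the integral chain complex of $(H, B')$ or of $(V_i, Z_i)$.
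These complexes are acyclic, and their torsion vanishes because they are defined over $\IZ$.
So $M \subset W$ is a simple homotopy equivalence.
The same holds for $M' \subset W$, and the $s$-cobordism theorem gives the claim.
\end{proof}

\section{Weighted norms on $M$} \label{sec:norms}
The first norm that we need is the energy norm
\[ \Vert h \Vert_E^2 = \int_M |\nabla h|^2 + s^{-2} |h|^2. \]
On $U$ the metrics $g$ and $g_0$ are uniformly equivalent.
So if we cut off near $\partial U$ and apply (\ref{eq:HardyAH}) on each slice of $\cA \times S$, we obtain for every tensor $h$
\begin{equation} \label{eq:Hardy}
\Vert h \Vert_E^2 \leq C \int_M |\nabla h|^2 + |h|^2.
\end{equation}

By Lemma \ref{Lem:approx}(b), the metric $s(x)^{-2} g$ has uniformly bounded curvature, with all derivatives, on a ball of fixed radius around any point $x \in M$.
We pull back tensors by its exponential map to a ball of small fixed radius in $T_x M$.
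We denote their H\"older norms on this ball by $\Vert h \Vert_{j, \alpha; x}$, where $\alpha \in (0,1)$ is fixed.
They are normalized so that the terms of integer order are comparable to $s^i |\nabla^i h|_g$.
Put $|h|_2 = |h| + s |\nabla h| + s^2 |\nabla^2 h|$ and define
\begin{alignat*}{1}
\Vert h \Vert_{*} &= \sup_{x \in M} s(x)^{1/2} \Vert h \Vert_{2, \alpha; x} + \ell^{-1/2} \big\Vert s^{-1} |h|_2 \big\Vert_{L^2}, \\
\Vert f \Vert_{\circ} &= \sup_{x \in M} s(x)^{5/2} \Vert f \Vert_{0, \alpha; x} + \ell^{-1/2} \Vert s f \Vert_{L^2}.
\end{alignat*}
The factor $\ell^{-1/2}$ accounts for the length of the collapsed circle.

\begin{Lemma} \label{Lem:error}
$\Vert \cE \Vert_{\circ} \leq C \ell^{5/6}$.
\end{Lemma}
\begin{proof}
We use Lemma \ref{Lem:approx}(c).
First, $s^{5/2} \min \{ 1, \ell s^{-3} \} \leq \ell^{5/6}$.
Second, the volume of $\{ \rho \leq 1, \; s \leq R \}$ is at most $C \ell R^3$.
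Therefore
\[ \ell^{-1} \int_M s^2 |\cE|^2 \leq C \int_0^1 \min \{ 1, \ell^2 R^{-6} \} R^4 \, \dd R \leq C \ell^{5/3}. \qedhere \]
\end{proof}

\section{Perturbation to an Einstein metric} \label{sec:perturb}
From now on $L$ and $Q$ refer to $(M,g)$ unless we say otherwise.
The following two estimates will be proved in section \ref{sec:est}.
\begin{Proposition} \label{Prop:coercive}
There is a $\kappa > 0$ such that for small $\ell$ we have $Q(h) \geq \kappa \Vert h \Vert_E^2$ for all symmetric $2$-tensors $h$ on $M$.
\end{Proposition}
\begin{Proposition} \label{Prop:Linv}
There is a $\Lambda < \infty$ such that for small $\ell$ the operator $L : C^{2,\alpha} \to C^{0,\alpha}$ is invertible and $\Vert h \Vert_{*} \leq \Lambda \Vert L h \Vert_{\circ}$.
\end{Proposition}

\begin{proof}[Proof of Theorem \ref{Thm:main}]
Let $\beta_g h = \delta_g h + \frac12 \dd \tr_g h$ be the Bianchi operator and put
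\[ \Phi(h) = \Ric_{g+h} + 2(g+h) + \delta^*_{g+h} \beta_g h. \]
The derivative of $2\Phi$ at $0$ is $h \mapsto L h + \cE \circ h + h \circ \cE$.
Write $2 \Phi(h) = 2 \cE + L h + \cN(h)$.
We have $s^2 \cE = O(\ell^{2/3})$ and $s^2 \Rm = O(1)$.
So as long as $|h|_2$ and $|h'|_2$ are small,
\[ s^2 |\cN(h) - \cN(h')| \leq C \big( \ell^{2/3} + |h|_2 + |h'|_2 \big) |h - h'|_2, \]
and the corresponding inequality holds for the local H\"older norms.
Since $s \geq \ell$, we have $\Vert h \Vert_{2,\alpha;x} \leq \ell^{-1/2} \Vert h \Vert_*$.
Hence
\[ \Vert \cN(h) - \cN(h') \Vert_{\circ} \leq C \big( \ell^{2/3} + \ell^{-1/2} \Vert h \Vert_* + \ell^{-1/2} \Vert h' \Vert_* \big) \Vert h - h' \Vert_*. \]
By Lemma \ref{Lem:error} and Proposition \ref{Prop:Linv}, there is a constant $C_1$ such that for small $\ell$ the map $h \mapsto -L^{-1}(2\cE + \cN(h))$ is a contraction of the ball $\{ \Vert h \Vert_* \leq C_1 \ell^{5/6} \}$.
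Its fixed point $h$ solves $\Phi(h) = 0$.
It is smooth by elliptic regularity and satisfies
\begin{equation} \label{eq:small}
|h|_2 \leq C \ell^{1/3}.
\end{equation}

Put $\tilde g = g + h$ and $\omega = \beta_g h$.
Applying $\beta_{\tilde g}$ to $\Phi(h) = 0$ gives $\nabla^*\nabla \omega = \Ric_{\tilde g}(\omega)$, where the derivatives are those of $\tilde g$.
Moreover, $\Ric_{\tilde g} + 2 \tilde g = - \delta^*_{\tilde g} \omega$ is bounded by $C \ell^{1/3} s^{-2}$.
So
\[ \int_M |\nabla \omega|^2 + 2 |\omega|^2 \leq C \ell^{1/3} \int_M s^{-2} |\omega|^2. \]
By (\ref{eq:Hardy}), applied to the function $|\omega|$, this forces $\omega = 0$ for small $\ell$.
Thus $\Ric_{\tilde g} = -2 \tilde g$.

By (\ref{eq:small}), the quadratic forms of $g$ and $\tilde g$ differ by at most $C \ell^{1/3} \Vert \cdot \Vert_E^2$.
So $\tilde g$ is strictly stable by Proposition \ref{Prop:coercive}.
Its volume is $(1+o(1)) \vol B \cdot \vol Y$, which tends to infinity along the sequence of Lemma \ref{Lem:B}.
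By Proposition \ref{Prop:top}, all these metrics live on $\partial(D^4 \times Y)$.
\end{proof}

If $K$ is a group as at the end of section \ref{sec:constr}, then the contraction preserves $K$-invariant tensors.
So $\tilde g$ is $K$-invariant as well.

\begin{proof}[Proof of Corollary \ref{Cor:main}]
Metrics with the same nonzero Einstein constant and different volumes are not homothetic.
So we only have to find suitable manifolds $X$.

In every dimension $m \geq 3$ there is a closed hyperbolic manifold with an embedded two-sided nonseparating totally geodesic hypersurface (\cite{Mil}).
Cutting along it gives a connected manifold $Y$ with two boundary components.
After rescaling, its double satisfies the hypotheses of Theorem \ref{Thm:main} by Lemma \ref{Lem:stable}(a).
This proves the first assertion.

For the second assertion, let $P$ be a compact right-angled hyperbolic polytope of dimension $m \in \{3,4\}$.
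Suppose that its facets are colored by $1, \ldots, k$, such that facets of the same color are disjoint and each color occurs at least twice.
As in \cite{DJ}, we glue $2^k$ copies of $P$ to a closed hyperbolic manifold $X_0$ with commuting reflections $\sigma_1, \ldots, \sigma_k$.
It has the fundamental domain $T_0 = P$, and the fixed set of $\sigma_i$ is the preimage of the facets of color $i$.

We construct strictly stable Einstein manifolds $X_j$ of dimension $m + 3j$ by induction.
They will have commuting reflections $\sigma_{j+1}, \ldots, \sigma_k$ and a fundamental domain $T_j$ with a surjection to $P$, such that the fixed set of $\sigma_i$ is again the preimage of the facets of color $i$.
Given $X_{j-1}$, we carry out our construction with $\sigma = \sigma_j$ and $K = \langle \sigma_{j+1}, \ldots, \sigma_k \rangle$.
For $S_0$ we take the preimage of one facet of color $j$, and for $S_1$ the preimage of the others.
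Let $X_j = (M, \tilde g)$.
The group $K$ acts on the second factors in (\ref{eq:decomp}).
So its generators are reflections of $X_j$ with the required fixed sets, and $T_j$ arises from $T_{j-1}$ as in Lemma \ref{Lem:pi1}.
By that lemma all $T_j$ are $3$-connected, and in particular so is $X_k = T_k$.
In the last step, Theorem \ref{Thm:main} provides infinitely many metrics on $X_k$.

The right-angled dodecahedron has a coloring by $4$ colors and the right-angled $120$-cell has a coloring by $5$ colors.
In both cases each color occurs at least three times.
Reflecting repeatedly in a pair of opposite facets gives right-angled polytopes with arbitrarily many facets and with induced colorings, in which each color still occurs at least twice.
By splitting color classes we obtain every $k \geq 4$ if $m = 3$ and every $k \geq 5$ if $m = 4$.
This covers the dimensions $15, 18, 21, \ldots$ and $19, 22, 25, \ldots$.
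The products of the latter examples with a fixed one of dimension $19$ cover the dimensions $38, 41, 44, \ldots$ by Lemma \ref{Lem:stable}(b).
\end{proof}

\section{Estimates for $L$} \label{sec:est}
In this section we use Propositions \ref{Prop:AHcoercive} and \ref{Prop:Liouville} on the Atiyah--Hitchin metric, which are proved in the next section.
The symbol $o(1)$ stands for quantities that tend to $0$ with $\ell$, uniformly in $h$.
We begin with tensors which are supported away from the Atiyah--Hitchin cores.

\begin{Lemma} \label{Lem:outer}
There is a $\kappa_1 > 0$ such that for small $\ell$ we have $Q(h) \geq \kappa_1 \Vert h \Vert_E^2$ whenever $h$ is supported in $\{ s \geq \ell^{2/3} \}$.
\end{Lemma}
\begin{proof}
On the support of $h$ we have $\ell s^{-1} \leq \ell^{1/3}$, and $g - g_\infty = O(\ell^{1/3})$ by Lemma \ref{Lem:approx}(a).
So we may replace $g$ by $g_\infty$ at the cost of an error $o(1) \Vert h \Vert_E^2$.
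We then lift $h$ to $\widehat{M}$.

\medskip
$1^\circ$ \quad We first make $h$ invariant on the twisted part of the circle bundle.

The circle acts isometrically on $\Omega = \{ \rho \leq 2 \}$.
Write $h = h_0 + h_1$ on $\Omega$, where $h_0$ is the average of $h$ under this action.
This decomposition is orthogonal with respect to every invariant quadratic form.
The Killing field $\partial_\psi$ satisfies $|\partial_\psi| \leq C \ell$ and $|\nabla \partial_\psi| \leq C (\ell + \ell^2 s^{-2}) = o(1)$.
So the Poincar\'e inequality on the circle gives
\[ \int_\Omega |h_1|^2 \leq C \int_\Omega |\mathcal{L}_{\partial_\psi} h_1|^2 \leq C \ell^2 \int_\Omega |\nabla h_1|^2 + o(1) \int_\Omega |h_1|^2, \]
and hence $\int_\Omega |h_1|^2 \leq C \ell^2 \Vert h \Vert_E^2$.

Let $\zeta_1(\rho)$ be a function with values in $[0,1]$ which vanishes for $\rho \leq 1$ and equals $1$ for $\rho \geq \frac32$.
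Put $h' = h_0 + \zeta_1 h_1$ on $\Omega$ and $h' = h$ elsewhere.
We have
\[ |\nabla (\zeta_1 h_1)|^2 \leq |\nabla h_1|^2 + C |h_1| |\nabla h_1| + C |h_1|^2, \]
and $|\Rm| \leq C \ell^{-1}$ on the support of $h_1$.
It follows that
\[ Q(h) \geq Q(h') - o(1) \Vert h \Vert_E^2, \qquad \Vert h - h' \Vert_{L^2} \leq C \ell \Vert h \Vert_E, \qquad \Vert h' \Vert_E \leq C \Vert h \Vert_E. \]

\medskip
$2^\circ$ \quad Next, we transplant $h'$ to $B \times X$.

On $\{ \rho \leq 1 \}$ the tensor $h'$ is invariant.
With respect to the splitting into horizontal and vertical vectors, it is given by a symmetric $2$-tensor, a $1$-form and a function on $D \times X$.
These vanish near $\{0\} \times S$.
The same data define an invariant tensor on the part $\{ \rho \leq 1 \}$ of $B \times X$.
Since $\eta = \dd\psi$ for $\rho \geq \frac34$, we can continue it by $h'$ to a tensor $h''$ on all of $B \times X$.

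The two circle bundles have the same base metric and the same fibre lengths.
So $\Vert h'' \Vert_{L^2} = \Vert h' \Vert_{L^2}$.
They differ only in the curvature $\dd\eta = O(s^{-2})$.
In adapted orthonormal frames, this changes the Levi-Civita connection by $O(\ell s^{-2})$ and the curvature tensor by $O(\ell s^{-3})$.
Therefore $Q(h') \geq Q_{B \times X}(h'') - o(1) \Vert h \Vert_E^2$.
With $\lambda_0 = \min \{ 1, \lambda(g_X) \} > 0$, Lemma \ref{Lem:stable} and $1^\circ$ now give
\begin{equation} \label{eq:L2bound}
Q(h) \geq \lambda_0 \int |h|^2 - o(1) \Vert h \Vert_E^2.
\end{equation}

\medskip
$3^\circ$ \quad By Lemma \ref{Lem:approx}(b) we also have
\[ Q(h) \geq \int |\nabla h|^2 - C \int |h|^2 - o(1) \Vert h \Vert_E^2. \]
We add a large multiple of (\ref{eq:L2bound}) to this inequality and conclude with (\ref{eq:Hardy}).
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop:coercive}]
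Suppose first that $h$ is supported in $\{ s \leq \ell^{1/3} \}$, where $g$ is the product metric $g_0$.
The curvature of $\cA$ only acts on the block of $h$ which is tangent to $\cA$, and the curvature of $S$ is bounded.
The inequalities in Proposition \ref{Prop:AHcoercive} and (\ref{eq:HardyAH}) are scale invariant.
Applying them on each slice, we get for some $\kappa_2 > 0$
\[ Q(h) \geq 2 \kappa_2 \Vert h \Vert_E^2 - C \int |h|^2 \geq (2 \kappa_2 - C \ell^{2/3}) \Vert h \Vert_E^2 \geq \kappa_2 \Vert h \Vert_E^2. \]

For general $h$, choose a function $\theta$ of $s$ which is $0$ for $s \leq \ell^{2/3}$ and $\frac{\pi}2$ for $s \geq \ell^{1/3}$, such that $|\nabla \theta| \leq C (s |\log \ell|)^{-1}$.
Put $h_1 = h \cos\theta$ and $h_2 = h \sin\theta$.
Then
\[ |\nabla h_1|^2 + |\nabla h_2|^2 = |\nabla h|^2 + |\nabla\theta|^2 |h|^2. \]
So $\Vert h_1 \Vert_E^2 + \Vert h_2 \Vert_E^2 \geq \Vert h \Vert_E^2$.
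By the first paragraph and Lemma \ref{Lem:outer},
\[ Q(h) = Q(h_1) + Q(h_2) - \int |\nabla\theta|^2 |h|^2 \geq \big( \min \{ \kappa_1, \kappa_2 \} - C |\log \ell|^{-2} \big) \Vert h \Vert_E^2. \qedhere \]
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop:Linv}]
By Proposition \ref{Prop:coercive}, the self-adjoint elliptic operator $L$ is positive and hence invertible.
Let $f = Lh$.
Then $\kappa \Vert h \Vert_E^2 \leq \Vert s f \Vert_{L^2} \Vert h \Vert_E$, and so
\begin{equation} \label{eq:energy}
\Vert h \Vert_E \leq C \ell^{1/2} \Vert f \Vert_\circ.
\end{equation}
Since $|\nabla s| \leq C$ and $|\Rm| \leq C s^{-2}$, commuting derivatives and integrating by parts gives $\Vert s \nabla^2 h \Vert_{L^2} \leq C ( \Vert s f \Vert_{L^2} + \Vert h \Vert_E )$.
This bounds the integral part of $\Vert h \Vert_*$.
By the Schauder estimates, it remains to show that
\[ \mu := \max_M s^{1/2} |h| \leq C \Vert f \Vert_\circ. \]
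Let $x$ be a point at which this maximum is attained.

On $\IR^3$ we have $\triangle r^{-1/2} = -\frac14 r^{-5/2}$, where $\triangle = - \nabla^*\nabla$.
So by Lemma \ref{Lem:approx} and its proof we can fix a large constant $A$ and a small constant $r_1 < r_0$ such that
\begin{equation} \label{eq:barrier}
\triangle s^{-1/2} \leq -\tfrac15 s^{-5/2} \quad \text{and} \quad |2 \mathring{R} h| \leq \tfrac1{10} s^{-2} |h| \qquad \text{on } \{ A \ell \leq s \leq r_1 \}.
\end{equation}
There are three cases.

\medskip
$1^\circ$ \quad $s(x) \geq r_1$.

The curvature is uniformly bounded on a ball of small fixed radius around $x$.
We claim that this ball has volume at least $\ell/C$.
If $\rho(x) \leq 2$, this holds because the ball contains the preimage of a ball of fixed radius in $D \times X$, with fibres of length at least $\ell$.
Otherwise it suffices to consider a ball in $B$ whose radius is small compared to the Margulis constant.
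By the Margulis Lemma and Lemma \ref{Lem:B}(i), the corresponding ball in hyperbolic space covers each of its points at most $C/\ell$ times.
This proves the claim.

On our ball we have $-\triangle |h| \leq C |h| + |f|$.
The mean value inequality under a lower Ricci curvature bound (\cite{Sal}) and (\ref{eq:energy}) now give
\[ |h|(x) \leq C \ell^{-1/2} \Vert h \Vert_{L^2} + C \Vert f \Vert_\circ \leq C \Vert f \Vert_\circ. \]

\medskip
$2^\circ$ \quad $A \ell \leq s(x) \leq r_1$.

The function $|h| - \mu s^{-1/2}$ attains its maximum $0$ at $x$.
By Kato's inequality and (\ref{eq:barrier}), we have at this point
\[ - \Vert f \Vert_\circ s^{-5/2} - \tfrac1{10} \mu s^{-5/2} \leq \triangle |h| \leq - \tfrac15 \mu s^{-5/2}. \]
Hence $\mu \leq 10 \Vert f \Vert_\circ$.

\medskip
$3^\circ$ \quad $s(x) \leq A \ell$.

If the estimate failed, then there would be a sequence in this case with $\ell \to 0$, $\mu = \ell^{1/2}$ and $\ell^{-1/2} \Vert f \Vert_\circ \to 0$.
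After passing to a subsequence, the pointed manifolds $(M, \ell^{-2} g, x)$ converge smoothly to $\cA \times \IR^{m-1}$.
With respect to the rescaled metrics, the tensors $\ell^{-2} h$ have norm at most $\hat r^{-1/2}$, with equality at $x$, and their images under $L$ tend to $0$ locally in $C^{0,\alpha}$.
By the Schauder estimates they subconverge to a nonzero solution of $L h_\infty = 0$ on $\cA \times \IR^{m-1}$ with $|h_\infty| \leq \hat r^{-1/2}$.
This contradicts Proposition \ref{Prop:Liouville}.
\end{proof}

\section{Variations of the Atiyah--Hitchin metric} \label{sec:AH}
In this section $L$ and $Q$ refer to $\cA$ or to its product with a Euclidean space.

\begin{Proposition} \label{Prop:AHcoercive}
There is a $\kappa_0 \in (0,1)$ such that $Q(h) \geq \kappa_0 \int |\nabla h|^2$ for all compactly supported symmetric $2$-tensors $h$ on $\cA$.
\end{Proposition}

We orient $\cA$ so that $\Lambda^+$ is trivialized by the three K\"ahler forms.
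The proof rests on the following strengthening of (A4).
\begin{Lemma} \label{Lem:ASD}
A closed anti-self-dual $2$-form $\xi$ on $\cA$ with $\int \hat r^{-2} |\xi|^2 < \infty$ vanishes.
\end{Lemma}
\begin{proof}
The form $\xi$ is harmonic, so $|\nabla^*\nabla \xi| \leq C \hat r^{-3} |\xi|$ by the Weitzenb\"ock formula.
Balls of radius $\hat r/2$ in the end have volume comparable to $\hat r^3$.
Hence the mean value inequality gives $|\xi|^2 \leq C \hat r^{-1}$.

Closed anti-self-dual forms satisfy the refined Kato inequality $|\nabla \xi|^2 \geq \frac32 |\nabla |\xi||^2$ (\cite{Sea}).
So wherever $u = |\xi|^{1/2}$ is positive, we have
\[ -\triangle u \leq C_0 \hat r^{-3} u. \]
For $\varepsilon \in (0,1]$ put $w = \hat r^{-4/5} + \varepsilon$.
By (A2), the function $-\triangle w$ is asymptotic to $\frac4{25} \hat r^{-14/5}$.
Thus there is an $R_1$, independent of $\varepsilon$, such that $-\triangle w > C_0 \hat r^{-3} w$ on $\{ \hat r \geq R_1 \}$.
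The quotient $u/w$ therefore has no positive local maximum in the interior of this set, and it tends to $0$ at infinity.
So it is bounded by its maximum on $\{ \hat r = R_1 \}$.
Letting $\varepsilon \to 0$, we obtain $|\xi| \leq C \hat r^{-8/5}$.
Since $\cA$ has cubic volume growth, $\xi$ lies in $L^2$, and it vanishes by (A4).
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop:AHcoercive}]
The bundle of symmetric $2$-tensors splits as $\IR \oplus (\Lambda^+ \otimes \Lambda^-) \cong \IR \oplus (\Lambda^-)^3$.
On a hyperk\"ahler $4$-manifold this splitting is parallel and identifies $L$ with the Hodge Laplacian on each summand.
So it suffices to show that
\[ \int |\dd\xi|^2 + |\dd^* \xi|^2 = \int |\nabla \xi|^2 + \langle \mathcal{R} \xi, \xi \rangle \geq \kappa_0 \int |\nabla \xi|^2 \]
for compactly supported anti-self-dual forms $\xi$.
Here $\mathcal{R}$ is the curvature term in the Weitzenb\"ock formula, and $|\mathcal{R}| \leq C \hat r^{-3}$.

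If this was false, then there would be forms $\xi_i$ with $\int |\nabla \xi_i|^2 = 1$ for which the left hand side tends to $0$.
By (\ref{eq:HardyAH}), the integrals $\int \hat r^{-2} |\xi_i|^2$ are bounded.
So a subsequence converges in $L^2_{\mathrm{loc}}$ to a closed anti-self-dual form $\xi$ with $\int \hat r^{-2} |\xi|^2 < \infty$.
By Lemma \ref{Lem:ASD} we have $\xi = 0$.
Moreover, the integral of $\hat r^{-3} |\xi_i|^2$ over $\{ \hat r \geq R \}$ is at most $C/R$.
Hence $\int \langle \mathcal{R} \xi_i, \xi_i \rangle \to 0$.
But by the choice of the $\xi_i$, these integrals tend to $-1$.
\end{proof}

\begin{Proposition} \label{Prop:Liouville}
Let $h$ be a symmetric $2$-tensor on $\cA \times \IR^d$ with $L h = 0$ and $|h| \leq \hat r^{-1/2}$.
Then $h \equiv 0$.
\end{Proposition}
\begin{proof}
The curvature only acts on the block of $h$ which is tangent to $\cA$.
So the inequality of Proposition \ref{Prop:AHcoercive} also holds on $\cA \times \IR^d$.
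For every solution of $L k = 0$ and every compactly supported function $\phi$, it gives
\begin{equation} \label{eq:Cacc}
\kappa_0 \int |\nabla (\phi k)|^2 \leq Q(\phi k) = \int |\nabla \phi|^2 |k|^2.
\end{equation}

Denote the coordinates on $\IR^d$ by $y$ and put $\Omega_R = \{ \hat r \leq R, \; |y| \leq R \}$.
All derivatives $\partial_y^j h$ lie in the kernel of $L$.
Applying (\ref{eq:Cacc}) to them one after the other, we find for large $R$
\[ \int_{\Omega_R} |\partial_y^j h|^2 \leq C_j R^{-2j} \int_{\Omega_{2^j R}} |h|^2 \leq C_j' R^{d + 3 - 2j}. \]
So $\partial_y^j h = 0$ for large $j$, and $h$ is a polynomial in $y$.
Being bounded, it does not depend on $y$.

We can therefore use (\ref{eq:Cacc}) with integrals over $\cA$ only.
Choose $\phi$ equal to $1$ on $\{ \hat r \leq R \}$ and to $0$ on $\{ \hat r \geq 2R \}$, with $|\nabla \phi| \leq C/R$.
Together with (\ref{eq:HardyAH}) we obtain
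\[ \int_{\{ \hat r \leq R \}} \hat r^{-2} |h|^2 \leq C \int_{\{ R \leq \hat r \leq 2R \}} \hat r^{-2} |h|^2. \]
Since $|h|^2 \leq \hat r^{-1}$, the right hand side is bounded independently of $R$.
Hence $\hat r^{-2} |h|^2$ is integrable on $\cA$.
But then the right hand side tends to $0$ as $R \to \infty$, and so $h \equiv 0$.
\end{proof}

\end{document}
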